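\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\g{\mathfrak g}
\def\hg{\widehat{\mathfrak g}}
\def\Sl{\mathfrak{sl}}
\def\CC{\mathcal C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\RR{\mathcal R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Fp{\mathbb F_p}
\def\sP{\mathsf P}
\def\sQ{\mathsf Q}
\def\sa{\mathsf a}
\def\a{\alpha}
\def\b{\beta}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\lw{\operatorname{lw}}
\def\wt{\operatorname{wt}}
\def\End{\operatorname{End}}

\title{\bf Unique factorization of simple modules\\ over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

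\begin{document}
\maketitle

\begin{abstract}
We prove that a finite-dimensional simple module over a quantum affine algebra of
type $A_n$ or $D_n$, real or not, is a tensor product of prime modules in only one
way. Unique factorization follows for the dual canonical bases of types $A,D,E$
and for the irreducible representations of $p$-adic general linear groups. The
proof rests on three properties of the Newton polytopes of $q$-characters, which
we establish in all simply-laced types.
\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize \tableofcontents}

\section{Introduction}

\subsection{}
Fix a simply-laced simple Lie algebra $\g$, with Coxeter number $h$, and a
number $q\in\C^*$ of infinite order. We write $\CC$ for the monoidal category of
finite-dimensional modules of type~$1$ over the quantum affine algebra
$U_q(\hg)$. Following Chari and Pressley \cite{CP2}, a nontrivial simple object
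is called \emph{prime} if it is not a tensor product of two nontrivial objects.
For reasons of dimension, every simple object is a tensor product of primes. The
question treated here is whether these primes are determined by the object.

For $\g=\Sl_2$ they are \cite{CP1}. In higher rank there are far more primes. The
lack of a general factorization theorem, already for $\Sl_3$, led Hernandez and
Leclerc \cite{HL1} to study a sequence of subcategories $\CC_\ell$ by means of
cluster algebras. Their programme gave a complete answer for $\CC_1$
\cite{HL1,N2}. For arbitrary $\ell$, the cluster monomials are now known to be
classes of simple objects \cite{Q,KKOP}. Very recently, Sakamoto \cite{S} proved
that the prime factorization of a simple object $S$ is unique when $S$ is
\emph{real}, that is, when $S\otimes S$ is simple.

These results do not apply to the non-real simple objects discovered by Leclerc
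\cite{L}, and as far as we know the general question has remained open. The
Grothendieck ring of $\CC$ is a polynomial ring, but this does not settle it:
nothing forces a divisor of a simple class to be a simple class. The difficulty
can be seen in the irreducible characters $\chi_k$ of $SL_2$, which satisfy
$\chi_3=\chi_1(\chi_2-\chi_0)$. (For simple Lie algebras, unique factorization of
tensor products is a theorem of Rajan \cite{R}.)

\subsection{}
Our main result is the following.

\begin{theorem}\label{main}
Let $S$ be a simple object of $\CC$. Suppose that $\g$ is of type $A_n$ or $D_n$,
or that $\g$ is of type $E_n$ and $S$ belongs to $\CC_\ell$ with $\ell<h/2$. If
\[
S\cong P_1\otimes\cdots\otimes P_a\cong P'_1\otimes\cdots\otimes P'_b
\]
with all $P_j$ and $P'_j$ prime, then $a=b$ and, after renumbering,
$P_j\cong P'_j$ for every $j$.
\end{theorem}

The range in type $E_n$ is large enough to give unique factorization for the dual
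canonical basis in all types $A,D,E$ (Corollary~\ref{dcb}). It follows that every
irreducible representation of $GL_n$ over a non-archimedean local field is
parabolically induced, in a unique way, from irreducible representations which
are not themselves induced (Corollary~\ref{padic}).

\subsection{}
The proof uses the Newton polytope $N(m)$ of the $q$-character of the simple
module $L(m)$ with highest $l$-weight $m$. We obtain three results, for all
simple modules in all simply-laced types.
\begin{itemize}
\item[(a)] The vertex of $N(m)$ lying in a given generic direction is an
$l$-weight of multiplicity one, and it determines $m$ (Theorem~\ref{extremal}).
\item[(b)] We have $N(km)=kN(m)$ for every $k\ge1$ (Theorem~\ref{saturation}).
\item[(c)] The support function of $N(m)$, evaluated at $n$, can also be read off
from $N(n)$. It is the rate of growth of the poles of the $R$-matrices of
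$L(m)$ with $L(kn)$ (Theorem~\ref{reciprocity}).
\end{itemize}

These statements have close relatives. Fei \cite{F1,F2} studied the vertices and
the duality of Newton polytopes of $F$-polynomials of quiver representations.
Cheung, Magee, Mandel and Muller \cite{CMMM} proved valuative independence and
reciprocity for theta functions, which are the counterparts of (a) and (c).
Newton polytopes were related to poles of $R$-matrices by Cao \cite{C} when one
module is a cluster monomial, and Sakamoto \cite{S} obtained an inequality in
general. Our proofs do not use cluster algebras. For (b) we borrow the toric
Frobenius splitting, applied to cluster algebras in \cite{BMRS}. For (c) we use
extreme diagonal entries of $R$-matrices, as in \cite{FR,FM,HZ}.

\subsection{}
The paper is arranged as follows. Section~\ref{sec2} collects notation and known
facts. Section~\ref{sec3} proves (a) and (b), and shows that a factorization of
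a simple class in the Grothendieck ring yields a Minkowski decomposition of its
polytope. Section~\ref{sec4} proves (c).

In Section~\ref{sec5} we bound from below certain composition multiplicities of a
tensor product by those of the products of consecutive factors. The argument
combines highest weight vectors, in the spirit of \cite[\S8]{HL1} and \cite{H},
with the positivity of the grading of quiver Hecke algebras, exploited earlier in
\cite{KKKO}. To reach the quiver Hecke algebras we increase the rank of $\g$, a
device also used by Fujita and Qin \cite{FQ}.

In Section~\ref{sec6} we show that two factorizations of a simple object have a
common refinement, and we deduce Theorem~\ref{main}. Section~\ref{sec7} gives the
applications.

\subsection{}
Two things are not proved here. In type $E_n$ we do not obtain
Theorem~\ref{main} for the whole of $\CC$, because the rank cannot be increased
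indefinitely. This affects only Section~\ref{sec5}. Also, we do not address the
remaining half of the conjecture of \cite{HL1}, which predicts that every real
simple object of $\CC_\ell$ is a cluster monomial.

\section{Representations of $U_q(\hg)$ and $q$-characters}\label{sec2}

\subsection{}
Let $(a_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, and let $i\mapsto i^*$ be
the involution of $I$ induced by $-w_0$. We let $U$ be the quotient of $U_q(\hg)$
in which the central element is $1$. It has Drinfeld generators $x^\pm_{i,r}$,
$h_{i,s}$, $k_i^{\pm1}$. The $h_{i,s}$ and $k_i^{\pm1}$ generate a commutative
subalgebra $U^0$. Each $x^\pm_{i,r}$ is an eigenvector for conjugation by $k_j$,
and
\begin{equation}\label{rel}
[h_{j,s},x^\pm_{i,r}]=\pm\frac{[sa_{ij}]_q}{s}\,x^\pm_{i,r+s},\qquad
[x^+_{i,r},x^-_{j,r'}]\in U^0 .
\end{equation}

The algebra $U$ is graded by the root lattice of $\g$. Let $U_{>0}$ (resp.\
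$U_{<0}$) be the sum of the components whose degree is a nonempty sum of positive
(resp.\ negative) roots. For $s>0$ and $r\ge0$, the coproduct satisfies
\begin{equation}\label{cop}
\begin{aligned}
\Delta(h_{i,s})&\in h_{i,s}\otimes1+1\otimes h_{i,s}+U_{<0}\otimes U_{>0},\\
\Delta(x^+_{i,r})&\in x^+_{i,r}\otimes1+U\otimes U_{>0},\\
\Delta(x^-_{i,r})&\in 1\otimes x^-_{i,r}+U_{<0}\otimes U .
\end{aligned}
\end{equation}
The first line is \cite[Prop.~7.1]{D}. The other two follow from it and from the
case $r=0$, by taking commutators with $\Delta(h_{i,1})$.

\subsection{}
Choose $\xi:I\to\{0,1\}$ taking different values on adjacent vertices. Let $\sP$
be the free abelian group on the symbols $y_{i,r}$ with $r\equiv\xi_i \pmod 2$.
We write its elements as $\mu=\sum\mu_{i,r}y_{i,r}$, and we call $\mu$
\emph{dominant} if all $\mu_{i,r}\ge0$. For $r\not\equiv\xi_i\pmod2$, put
\[
\sa_{i,r}=y_{i,r-1}+y_{i,r+1}-\sum_{j:\,a_{ij}=-1}y_{j,r}.
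\]
These elements are linearly independent. Let $\sQ$ be the group and $\sQ^+$ the
monoid which they generate, and write $\mu\le\nu$ if $\nu-\mu\in\sQ^+$. Only
finitely many dominant elements lie below a given element of $\sP$. We denote by
$\mu\mapsto\bar\mu$ the automorphism of $\sP$ with $\overline{y_{i,r}}=-y_{i^*,r+h}$.

For a module $V$, the \emph{$l$-weight space} $V_\mu$ is the common generalized
eigenspace of $U^0$ on which $h_{i,s}$ and $k_i$ have the eigenvalues
\[
\frac{[s]_q}{s}\sum_r\mu_{i,r}q^{rs}\qquad\text{and}\qquad q^{\sum_r\mu_{i,r}} .
\]
The modules $V$ with $V=\bigoplus_{\mu\in\sP}V_\mu$ form a monoidal subcategory
$\CC_\Z$. We write $R$ for its Grothendieck ring. The \emph{$q$-character} of $V$
is $\chi_q(V)=\sum_\mu\dim V_\mu\,e^\mu\in\Z[\sP]$, and we put
$Y_{i,r}=e^{y_{i,r}}$. The following facts are proved in \cite{FR,FM}; see also
\cite[\S3, \S5]{HL1}.
\begin{itemize}
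\item[(A)] $R$ is a polynomial ring over $\Z$, and $\chi_q$ is an injective ring
homomorphism. We identify $R$ with its image.
\item[(B)] The simple objects $L(m)$ are labelled by the dominant $m\in\sP$. The
highest and lowest weight spaces of $L(m)$ are lines, of $l$-weights $m$ and
$\bar m$. All $l$-weights of $L(m)$ are $\le m$.
\item[(C)] For each $i\in I$, the ring $R$ is contained in the subring $\K_i$
generated by the $Y_{j,r}^{\pm1}$ with $j\ne i$ and by the elements
$t_{i,r}=Y_{i,r}(1+e^{-\sa_{i,r+1}})$.
\end{itemize}
The category $\CC_\ell$ consists of the objects whose composition factors $L(m)$
have $m_{i,r}=0$ unless $0\le r\le2\ell+1$.

By (B), every composition factor of $L(m_1)\otimes\cdots\otimes L(m_k)$ has the
form $L(m_1+\cdots+m_k-\a)$ with $\a\in\sQ^+$. We call $\a$ its \emph{depth}.
Exactly one composition factor has depth $0$.

\begin{example}\label{ex}
Take $\g=\Sl_2$ and omit the index $i$. Then $\sa_r=y_{r-1}+y_{r+1}$ and
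$\chi_q(L(y_r))=Y_r+Y_{r+2}^{-1}$. The product $L(y_0)\otimes L(y_2)$ has two
composition factors: $L(y_0+y_2)$, of depth $0$, and the trivial module, of depth
$\sa_1$.
\end{example}

\subsection{}\label{letters}
Let $V$ be an object of $\CC_\Z$, and let $E_i^\pm\subset\End V$ be the span of
the operators $x^\pm_{i,r}$, $r\in\Z$. By \eqref{rel}, the shift
$x^\pm_{i,r}\mapsto x^\pm_{i,r+1}$ is a well-defined automorphism of this
finite-dimensional space. In particular, the operators with $r\ge0$ already span
$E_i^\pm$.

Decompose $E_i^\pm$ into generalized eigenspaces for the shift. Again by
\eqref{rel}, each eigenvalue has the form $q^r$, and the corresponding subspace
$E^\pm_{i,r}$ satisfies
\begin{equation}\label{shift}
E^\pm_{i,r}\,V_\mu\subset V_{\mu\pm\sa_{i,r}}
\end{equation}
(compare \cite{Y}).

A vector is \emph{singular} if all the $x^+_{i,r}$ kill it. By the triangular
decomposition of $U$, it is then killed by $U_{>0}$. The singular vectors form a
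$U^0$-stable subspace. From \eqref{cop} we get:

\begin{lemma}\label{sing}
If $v\in V_\mu$ and $w\in W_\nu$ are singular, then $v\otimes w$ is singular and
belongs to $(V\otimes W)_{\mu+\nu}$. If $w$ is singular and $v$ is arbitrary, then
$x^+_{i,r}(v\otimes w)=x^+_{i,r}v\otimes w$ for $r\ge0$. \qed
\end{lemma}

\section{Newton polytopes}\label{sec3}

For a nonzero element $u$ of the group ring of $\sP$ over $\Z$ or over a field,
let $N(u)\subset\sP\otimes\R$ be the convex hull of the exponents occurring in
$u$. We have $N(uu')=N(u)+N(u')$. We abbreviate $N(\chi_q(L(m)))$ to $N(m)$.
Since $q$-characters have nonnegative coefficients,
\begin{equation}\label{sub}
N(m+n-\a)\subset N(m)+N(n)
\end{equation}
whenever $L(m+n-\a)$ is a composition factor of $L(m)\otimes L(n)$.

\subsection{}
A \emph{generic direction} is an injective homomorphism $\theta:\sP\to\R$. We
denote by $\lw_\theta(u)$ the exponent of $u$ on which $\theta$ is largest, and we
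write $\lw_\theta(V)=\lw_\theta(\chi_q(V))$.

\begin{theorem}\label{extremal}
Let $\theta$ be a generic direction, and let $V$ and $V'$ be simple objects of
$\CC_\Z$. The $l$-weight $\lw_\theta(V)$ has multiplicity one in $V$. If
$\lw_\theta(V)=\lw_\theta(V')$, then $V\cong V'$.
\end{theorem}

\begin{proof}
Let $W$ be any nonzero object of $\CC_\Z$, let $\mu=\lw_\theta(W)$, and let
$w\in W_\mu$ be an eigenvector of $U^0$. We claim that
\begin{equation}\label{claim}
(Uw)_\mu=\C w .
\end{equation}

Call the elements of the spaces $E^+_{i,r}$ (resp.\ $E^-_{i,r}$) of $W$ raising
(resp.\ lowering) letters. Let $F_n$ be the span of the vectors $e_1\cdots e_kw$,
where $k\le n$ and the $e_j$ are letters. By \eqref{rel}, $F_n$ is stable under
$U^0$, and $Uw=\bigcup_nF_n$. The commutator of a raising letter and a lowering
letter lies in the image of $U^0$. Hence, exchanging two such adjacent letters
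changes $e_1\cdots e_nw$ by an element of $F_{n-1}$.

Let $n>0$, and suppose that the shifts \eqref{shift} of $e_1,\dots,e_n$ add up to
zero. Then the raising letters have a total shift $\a\ne0$, and the lowering
letters have total shift $-\a$. If $\theta(\a)>0$, move all the raising letters
to the right. Their product kills $w$, because $W_{\mu+\a}=0$. If $\theta(\a)<0$,
do the same with the lowering letters. In both cases
$e_1\cdots e_nw\in F_{n-1}$. Thus $(F_n)_\mu=(F_{n-1})_\mu$, and \eqref{claim}
follows.

Taking $W=V$ proves the first assertion. For the second, take $W=V\oplus V'$ and
$w=(v,v')$, where $v$ and $v'$ span $V_\mu$ and $V'_\mu$. The submodule $Uw$
projects onto $V$ and onto $V'$, and it is proper by \eqref{claim}. So it is the
graph of an isomorphism.
\end{proof}

\begin{corollary}\label{indep}
Let $u=\sum_mc_m\,\chi_q(L(m))$ be a finite linear combination with coefficients
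in $\Z$ or in a field. If $c_m\neq0$, then $N(m)\subset N(u)$.
\end{corollary}

\begin{proof}
For a generic direction $\theta$, the leading terms of the $\chi_q(L(m))$ have
coefficient $1$ and distinct exponents. The largest of those with $c_m\ne0$
therefore survives in $u$. Hence $\max_{N(m)}\theta\le\max_{N(u)}\theta$ whenever
$c_m\neq0$. The restrictions of generic directions to a finite-dimensional
subspace of $\sP\otimes\R$ are dense among all linear forms, and the inclusion
follows.
\end{proof}

\begin{example}
In Example~\ref{ex}, $N(y_0)+N(y_2)$ is a parallelogram. Three of its vertices
span the triangle $N(y_0+y_2)$. The fourth is the point $N(0)$.
\end{example}

We fix once and for all a generic direction $\theta_0$ which is positive on all
the $\sa_{i,r}$; for instance, a small perturbation of the height of the
underlying weight. We write $\lw$ for $\lw_{\theta_0}$, so that $\lw(L(m))=m$. If
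$u\neq0$ is as in Corollary~\ref{indep}, then $m=\lw(u)$ is dominant and
$c_m\ne0$. Hence
\begin{equation}\label{lead}
N(\lw(u))\subset N(u).
\end{equation}

\subsection{}
We next compare the polytopes attached to the multiples of a highest $l$-weight.

\begin{theorem}\label{saturation}
For every dominant $m$ and every $k\ge1$, we have $N(km)=kN(m)$.
\end{theorem}

\begin{proof}
By \eqref{sub}, $N(km)\subset kN(m)$. It is enough to prove the opposite
inclusion when $k=p$ is prime. Let $R_p$ and $\K_{i,p}$ be the images of $R$ and
$\K_i$ in $\Fp[\sP]$.

We first check that $R_p=\bigcap_i\K_{i,p}$. The ring $\K_{i,p}$ is spanned by the
products $M\prod_rt_{i,r}^{n_r}$, where $M$ is a Laurent monomial in the $Y_{j,r}$
with $j\neq i$. Their leading monomials $M\prod_rY_{i,r}^{n_r}$ are pairwise
distinct. So if $u\ne0$ lies in every $\K_{i,p}$, then $n=\lw(u)$ is dominant.
Subtract a multiple of $\chi_q(L(n))$ to remove the leading term, and repeat.
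The successive leading exponents are distinct and dominant, and each lies below
an exponent of $u$. The process therefore stops, and $u\in R_p$.

Let $\phi$ be the linear endomorphism of $\Fp[\sP]$ with
\[
\phi(e^{p\mu})=e^\mu,\qquad \phi(e^\nu)=0\quad(\nu\notin p\sP).
\]
It satisfies $\phi(u^pu')=u\,\phi(u')$. Now $\K_{i,p}$ is spanned by the elements
$u^pu'$ with $u\in\K_{i,p}$ and $u'=M\prod_rt_{i,r}^{n_r}$, where $0\le n_r<p$.
The element $t_{i,r}$ is the sum of $Y_{i,r}$ and of $Y_{i,r+2}^{-1}$ multiplied by
a monomial in the $Y_{j,r+1}$, $j\neq i$. So in every monomial of $u'$, the
exponent of $Y_{i,r}$ lies between $-n_{r-2}$ and $n_r$. It is divisible by $p$
only if it is zero. Thus $\phi(u')$ involves no variable $Y_{i,r}$, and it belongs
to $\K_{i,p}$. This shows that $\phi$ preserves each $\K_{i,p}$, and hence $R_p$.

Finally, let $u\in R_p$ be the image under $\phi$ of the reduction of
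$\chi_q(L(pm))$. Then $\lw(u)=m$ and $N(u)\subset\frac1pN(pm)$. By \eqref{lead},
$N(m)\subset\frac1pN(pm)$.
\end{proof}

\subsection{}
Although a divisor of a simple class need not be a simple class, it always has
the Newton polytope of one.

\begin{proposition}\label{mink}
Suppose that $[L(m)]=u_1u_2$ in $R$, and put $m_j=\lw(u_j)$. Then $m_1$ and $m_2$
are dominant, $m=m_1+m_2$, and $N(m)=N(m_1)+N(m_2)$.
\end{proposition}

\begin{proof}
Leading exponents add under multiplication. By \eqref{sub} and \eqref{lead},
\[
N(m)\subset N(m_1)+N(m_2)\subset N(u_1)+N(u_2)=N(m).\qedhere
\]
\end{proof}

\section{Poles of $R$-matrices and reciprocity}\label{sec4}

\subsection{}
Define a bilinear pairing of $\sQ$ with $\sP$ by
\[
\langle\sa_{i,r},\mu\rangle=\mu_{i,r-1}-\mu_{i,r+1},
\]
and extend it to real coefficients. It satisfies
$\langle\bar\a,\bar\mu\rangle=\langle\a,\mu\rangle$. For dominant $m$ and $n$, put
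\[
f(m,n)=\max_{\mu\in N(m)}\langle\mu-m,\,n\rangle,\qquad
f'(m,n)=\max_{\nu\in N(n)}\langle\bar n-\nu,\,\bar m\rangle .
\]
Both numbers are nonnegative.

Let $V=L(m)$ and $W=L(n)$, with highest weight vectors $v^+$ and $w^+$. Let $V(z)$
be the twist of $V$ by the spectral parameter $z$. The universal $R$-matrix,
followed by the flip and divided by a scalar series, gives an intertwiner
\[
R_{m,n}(z):V(z)\otimes W\longrightarrow W\otimes V(z),\qquad
v^+\otimes w^+\mapsto w^+\otimes v^+,
\]
which is a rational function of $z$ (see \cite{FR}). Let $d(m,n)\ge0$ be the order
of its pole at $z=1$. The leading Laurent coefficient at $z=1$ is a nonzero
homomorphism $\rho:V\otimes W\to W\otimes V$.

\begin{theorem}\label{reciprocity}
For all dominant $m$ and $n$,
\[
f(m,n)=f'(m,n)=\lim_{k\to\infty}\frac{d(m,kn)}{k}\le d(m,n).
\]
\end{theorem}

The proof is given in \S\ref{proofrec}.

\begin{example}
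For $\Sl_2$, we find $f(y_0,y_2)=\langle-\sa_1,y_2\rangle=1$ and
$f'(y_0,y_2)=\langle-\sa_3,-y_2\rangle=1$, while $f(y_2,y_0)=f(y_0,y_0)=0$.
\end{example}

\subsection{}
Let $W_<$ be the sum of the weight spaces of $W$ other than the highest one. Let
$v^-$ be a lowest weight vector of $V$, and $V_>$ the sum of the other weight
spaces. Define rational functions $T_{m,n}(z)$ and $T'_{m,n}(z)$, with values in
$\End V$ and $\End W$ respectively, by
\begin{align*}
R_{m,n}(z)(v\otimes w^+)&\in w^+\otimes T_{m,n}(z)v+W_<\otimes V,\\
R_{m,n}(z)(v^-\otimes w)&\in T'_{m,n}(z)w\otimes v^-+W\otimes V_> .
\end{align*}

\begin{lemma}\label{corner}
Both $T_{m,n}$ and $T'_{m,n}$ have a pole of order exactly $d(m,n)$ at $z=1$.
\end{lemma}

\begin{proof}
If the order for $T_{m,n}$ were smaller, $\rho$ would map $V\otimes w^+$ into
$W_<\otimes V$. By \eqref{cop}, this last subspace is stable under the
$x^-_{i,r}$, $r\ge0$. Also by \eqref{cop}, for a weight vector $w$ the vector
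$x^-_{i,r}(v\otimes w)$ equals $v\otimes x^-_{i,r}w$, plus terms whose second
factor has higher weight. By descending induction on this weight,
$V\otimes w^+$ generates $V\otimes W$ under the same operators. Hence
$\operatorname{im}\rho\subset W_<\otimes V$.

Let $W'$ be the smallest subspace of $W$ with
$\operatorname{im}\rho\subset W'\otimes V$. It is the image of the contraction of
$\operatorname{im}\rho$ with a dual of $V$, so it is a submodule. But
$0\ne W'\subset W_<$, which contradicts the simplicity of $W$.

The argument for $T'_{m,n}$ is the same, using the $x^+_{i,r}$. They preserve
$W\otimes V_>$, and $v^-\otimes W$ generates $V\otimes W$ under them.
\end{proof}

\subsection{}
We recall the factorization of the universal $R$-matrix (\cite{D}; see
\cite{FR,FH}). On $V(z)\otimes W$ it acts as $\RR^+\RR^0\RR^-\RR^\infty$. Here
$\RR^+-1$ and $\RR^--1$ lie in completions of $U_{>0}\otimes U_{<0}$ and
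$U_{<0}\otimes U_{>0}$ respectively. The factor $\RR^\infty$ multiplies a product
of vectors of weights $\lambda,\lambda'$ by $q^{-(\lambda,\lambda')}$, and
\[
\RR^0=\exp\Bigl(-(q-q^{-1})\sum_{s>0}\sum_{i,j}\frac{s}{[s]_q}\,
\widetilde C_{ij}(q^s)\,z^s\,h_{i,s}\otimes h_{j,-s}\Bigr),
\]
where $\widetilde C(q)$ is the inverse of the matrix $([a_{ij}]_q)$.

On $V_\mu\otimes W_\nu$, the operator $\RR^0\RR^\infty$ has a single eigenvalue
$c(\mu,\nu)\in\C[[z]]^\times$. This function is bimultiplicative, and
\[
c(y_{i,r},y_{j,r'})=q^{-(\varpi_i,\varpi_j)}
\exp\Bigl(-\sum_{s>0}\frac{q^s-q^{-s}}{s}\,\widetilde C_{ij}(q^s)\,(q^{r-r'}z)^s\Bigr).
\]
Hence $c(\bar\mu,\bar\nu)=c(\mu,\nu)$, and
\[
c(\sa_{i,r},y_{j,r'})=c(y_{j,r},\sa_{i,r'})=
\Bigl(q^{-1}\,\frac{1-q^{r-r'+1}z}{1-q^{r-r'-1}z}\Bigr)^{\delta_{ij}},
\]
each expression being taken for those $r,r'$ for which it is defined. Thus, for
$\a\in\sQ$, the series $c(\a,\nu)$ and $c(\nu,\a)$ are rational. Counting zeros as
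poles of negative order, their orders of pole at $z=1$ are $\langle\a,\nu\rangle$
and $-\langle\a,\nu\rangle$.

The factors $\RR^\pm$ contribute neither to $T_{m,n}$ nor to $T'_{m,n}$. So
$c(m,n)\,T_{m,n}$ is obtained from $\RR^0\RR^\infty$ by evaluating the second
tensor factor on the character $n$ of $U^0$. Likewise, $c(m,n)\,T'_{m,n}$ is
obtained by evaluating the first tensor factor on $\bar m$. Consequently:
\begin{itemize}
\item[(i)] $T_{m,kn}=(T_{m,n})^k$ and $T'_{km,n}=(T'_{m,n})^k$;
\item[(ii)] $T_{m,n}$ acts on $V_\mu$ as $c(\mu-m,n)$ times a unipotent operator;
\item[(iii)] $T'_{m,n}$ acts on $W_\nu$ as $c(\bar m,\nu-\bar n)$ times a
unipotent operator.
\end{itemize}

\subsection{}\label{proofrec}
We now prove Theorem~\ref{reciprocity}. Take traces on the $l$-weight spaces in
(ii) and (iii). This shows that $T_{m,n}$ and $T'_{m,n}$ have poles of order at
least $f(m,n)$ and $f'(m,n)$. So both numbers are at most $d(m,n)$.

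If $X(z)$ is a nilpotent matrix of rational functions, the binomial formula shows
that the order of the pole of $(1+X(z))^k$ is bounded independently of $k$.
Therefore Lemma~\ref{corner} and (i)--(iii) give
\[
d(m,kn)=kf(m,n)+O(1),\qquad d(km,n)=kf'(m,n)+O(1).
\]
On the other hand, by Theorem~\ref{saturation},
\[
d(m,kn)\ge f'(m,kn)=kf'(m,n),\qquad d(km,n)\ge f(km,n)=kf(m,n).
\]
Letting $k\to\infty$, we obtain $f\ge f'$ and $f'\ge f$. \qed

\subsection{}
Let us say that $m$ and $n$ are \emph{compatible} if $f(m,n)=f(n,m)=0$.

\begin{corollary}\label{compat}
\begin{itemize}
\item[\rm(a)] If $L(m)\otimes L(n)$ is simple, then $m$ and $n$ are compatible.
\item[\rm(b)] Suppose that $n=n_1+n_2$ with $n_1,n_2$ dominant, and that
$N(n)=N(n_1)+N(n_2)$. If $m$ is compatible with $n$, then it is compatible with
$n_1$ and with $n_2$.
\item[\rm(c)] Suppose that $m$ and $n$ are compatible. If $\a\in\sQ$ is such that
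$m-\a$ is dominant and $N(m-\a)\subset N(m)$, then $\langle\a,n\rangle=0$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The map $\rho$ is injective, so it does not kill $v^+\otimes w^+$. Hence
$d(m,n)=0$. Since $R$ is commutative, $L(n)\otimes L(m)$ is simple too, and
$d(n,m)=0$. Now apply Theorem~\ref{reciprocity}.

(b) By the definitions,
\[
f(n,m)=f(n_1,m)+f(n_2,m),\qquad f'(m,n)=f'(m,n_1)+f'(m,n_2).
\]
All the terms are nonnegative, and $f=f'$.

(c) The points $m-\a$ and $\bar m-\bar\a$ belong to $N(m-\a)$, hence to $N(m)$.
The first point and the equality $f(m,n)=0$ give $\langle-\a,n\rangle\le0$. The
second point and the equality $f'(n,m)=0$ give
$\langle\a,n\rangle=\langle\bar\a,\bar n\rangle\le0$.
\end{proof}

\section{A tensor product inequality}\label{sec5}

\subsection{}
In this section we consider dominant elements $m_1,\dots,m_k$ satisfying the
following condition:
\begin{itemize}
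\item[$(*)$] $\g$ is of type $A_n$ or $D_n$; or $\g$ is of type $E_n$ and all the
$L(m_j)$ belong to $\CC_{h/2-1}$.
\end{itemize}

\begin{proposition}\label{ineq}
Assume $(*)$, and let $0\ne\a\in\sQ^+$. Denote by $n_j$ the number of composition
factors of depth $\a$ of $L(m_j)\otimes L(m_{j+1})$, and by $n$ the number of
those of $L(m_1)\otimes\cdots\otimes L(m_k)$. Suppose that
\begin{itemize}
\item[\rm(i)] no product $L(m_j)\otimes L(m_{j+1})$ has a composition factor of
depth $\b$ with $0<\b<\a$;
\item[\rm(ii)] if $n_j\ne0$, then $\langle\a,m_l\rangle=0$ for all $l\neq j,j+1$.
\end{itemize}
Then $n\ge n_1+\cdots+n_{k-1}$.
\end{proposition}

\begin{example}
Hypothesis (ii) cannot be omitted. For $\Sl_2$, take the sequence
$(y_2,y_0,y_2,y_0)$ and $\a=\sa_1$. Then $n_1=n_2=n_3=1$. But the class of the
product is $([L(y_0+y_2)]+1)^2$, and $n=2$.
\end{example}

\subsection{}\label{reduce}
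We begin with two reductions. Composition multiplicities do not depend on $q$
\cite{N1}, so we may take $q$ transcendental.

Next, suppose that the Dynkin diagram of $\g$ is a subdiagram of that of $\g'$.
We regard $\sP$ and $\sQ$ as subgroups of their analogues for $\g'$, by means of
the bases $y_{i,r}$ and $\sa_{i,r}$ respectively. Let $m'$ be dominant for $\g'$,
let $m\in\sP$ be obtained by deleting its coordinates outside $I$, and let
$\b\in\sQ^+$. Then $m'-\b$ has the same multiplicity in $L(m')$ as $m-\b$ has in
$L(m)$ \cite[\S5.4]{HL1}. By induction on $\b$, the number of composition factors
of depth $\b$ of a product of modules $L(m_j)$ is the same for $\g$ and for $\g'$.
The numbers $\langle\a,m_l\rangle$ do not change either.

In types $A$ and $D$ we can thus make $h$ even and as large as we please. After a
shift of the spectral parameter, we may assume in all cases that $h$ is even and
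that the $L(m_j)$ lie in $\CC_{h/2-1}$.

\subsection{}
The category $\CC_{h/2-1}$ is the category $\CC_Q$ of \cite{HL2} for a bipartite
orientation $Q$ of the Dynkin diagram. Let $(\G,\circ)$ be the monoidal category
of finite-dimensional graded modules over the quiver Hecke algebras of type $\g$,
in characteristic zero. Its tensor product is exact. We denote the grading shift
by $[d]$, and we say that $S[d]$ has \emph{degree} $d$ if $S$ is a self-dual
simple object. We shall use the following known results.

\begin{theorem}[\cite{VV,HL2,KKK,Fu}]\label{graded}
The self-dual simple objects $S(m)$ of $\G$ are labelled by the simple objects
$L(m)$ of $\CC_{h/2-1}$, and the following hold.
\begin{itemize}
\item[\rm(G0)] There is an exact monoidal functor $\F:\G\to\CC_{h/2-1}$ with
$\F(S(m)[d])\cong L(m)$.
\item[\rm(G1)] Every object $P$ has a finite decreasing filtration by subobjects
$P_{\ge d}$, such that $P_{\ge d}/P_{\ge d+1}$ is a direct sum of simple objects of
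degree $d$.
\item[\rm(G2)] There is a bilinear form $\kappa$ such that the composition factor
of depth $0$ of $S(m_1)\circ\cdots\circ S(m_k)$ has degree
$\sum_{a<b}\kappa(m_a,m_b)$. If $\a$ is the depth of a composition factor of such
a product and $\langle\a,m\rangle=0$, then $\kappa(\a,m)=\kappa(m,\a)=0$.
\item[\rm(G3)] Shift the product $S(m_1)\circ\cdots\circ S(m_k)$ so that its
factor of depth $0$ has degree $0$. Reversing the order of the factors then
changes the signs of the degrees of all composition factors.
\end{itemize}
\end{theorem}

Let us indicate where each statement comes from. The functor in (G0) is the
generalized Schur--Weyl duality of \cite{KKK}; for type $E$ see \cite{Fu}. By
\cite{VV}, the quiver Hecke algebras are graded Morita equivalent to
nonnegatively graded algebras with semisimple part of degree $0$. This gives (G1).

By \cite{VV} and \cite{HL2}, the graded Grothendieck ring of $\G$ is the
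$t$-deformed Grothendieck ring of $\CC_Q$. Under this identification $[S(m)]$ is
the $(q,t)$-character of $L(m)$, multiplied by a power of $t^{1/2}$ which depends
only on the weight $\wt(m)$ of $S(m)$. The $(q,t)$-characters are fixed by the bar
anti-automorphism, which gives (G3). Their leading monomials $t$-commute
according to a skew-symmetric form $\mathcal N$ with
$\mathcal N(\a,m)=\pm2\langle\a,m\rangle$. So (G2) holds with
$2\kappa(m,m')=\pm\mathcal N(m,m')-(\wt(m),\wt(m'))$, since the depth of a
composition factor has weight zero.

The four statements are insensitive to replacing $\circ$ by the opposite product.
Conventions on the coproduct therefore play no role.

\subsection{}
We can now prove Proposition~\ref{ineq}. Put $m=m_1+\cdots+m_k$ and
\[
P=S(m_1)\circ\cdots\circ S(m_k),\qquad P_j=S(m_j)\circ S(m_{j+1}),
\]
each shifted as in (G3). Let $n^{\ge e}$ and $n_j^{\ge e}$ count the composition
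factors of $P$ and of $P_j$ which have depth $\a$ and degree $\ge e$. We are going
to show that
\begin{equation}\label{half}
n^{\ge e}\ge\sum_jn_j^{\ge e}\qquad(e=0,1).
\end{equation}
This is enough. Indeed, the hypotheses also hold for the reversed sequence. By
(G3), the case $e=1$ for that sequence says that $n^{\le-1}\ge\sum_jn_j^{\le-1}$.
Adding the case $e=0$ for the original sequence gives the proposition.

If $e=1$, let $M_j=(P_j)_{\ge1}$. If $e=0$, let $M_j$ be the kernel of the
projection of $(P_j)_{\ge0}$ onto $S(m_j+m_{j+1})$, which exists by (G1). In both
cases $M_j$ is a subobject of $P_j$ with $n_j^{\ge e}$ composition factors of depth
$\a$, all of degree $\ge e$. By (i), it has no composition factor of depth $<\a$.

Let $\widetilde M_j\subset P$ be obtained by replacing $P_j$ by $M_j$ in the
product defining $P$, and put $M=\sum_j\widetilde M_j$. The object $\widetilde M_j$
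has no factor of depth $<\a$. Each of its factors of depth $\a$ arises as the
factor of depth $0$ of a product
\[
S(m_1)\circ\cdots\circ S(m_j+m_{j+1}-\a)[d]\circ\cdots\circ S(m_k),
\]
where $S(m_j+m_{j+1}-\a)[d]$ occurs in $M_j$. By (ii) and (G2), its degree in $P$
is again $d\ge e$. Since $M$ is a quotient of $\bigoplus_j\widetilde M_j$, it has
no factor of depth $<\a$, and its factors of depth $\a$ have degree $\ge e$. By
(G0) and (B), their number is $\dim\F(M)_{m-\a}$. Hence
\begin{equation}\label{bound}
n^{\ge e}\ge\dim\F(M)_{m-\a}.
\end{equation}

Now let
\[
Z_j=\F(M_j)_{m_j+m_{j+1}-\a}\subset L(m_j)\otimes L(m_{j+1}).
\]
This space has dimension $n_j^{\ge e}$. The module $\F(M_j)$ has no $l$-weight
strictly greater than $m_j+m_{j+1}-\a$, so $Z_j$ consists of singular vectors by
\eqref{shift}. Let $v_l$ be a highest weight vector of $L(m_l)$. By
Lemma~\ref{sing}, for $s_j\in Z_j$ the vector
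\[
\tilde s_j=v_1\otimes\cdots\otimes v_{j-1}\otimes s_j\otimes v_{j+2}\otimes\cdots\otimes v_k
\]
lies in $\F(M)_{m-\a}$.

Suppose that $\sum_j\tilde s_j=0$ with the $s_j$ not all zero, and let $j$ be the
largest index with $s_j\ne0$. Every $\tilde s_l$ with $l<j$ has $v_{j+1}$ in
position $j+1$. Hence $s_j=v\otimes v_{j+1}$ for some $v\in L(m_j)$. By
Lemma~\ref{sing}, $v$ is singular, so it is a multiple of $v_j$. This is
impossible, because $\a\neq0$.

Thus $\dim\F(M)_{m-\a}\ge\sum_j\dim Z_j$, and \eqref{half} follows from
\eqref{bound}. \qed

\section{Proof of the factorization theorem}\label{sec6}

\subsection{}
The main step is the following refinement property. Its indices are taken
modulo~$4$.

\begin{theorem}\label{refine}
Let $S$ be a simple object of $\CC_\Z$, lying in $\CC_{h/2-1}$ if $\g$ is of type
$E_n$. Suppose that
\[
S\cong V_1\otimes V_3\cong V_2\otimes V_4 .
\]
Then there are simple objects $L_1,\dots,L_4$ such that
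$V_j\cong L_j\otimes L_{j+1}$ for every $j$.
\end{theorem}

\begin{proof}
The $V_j$ are simple objects of $\CC_\Z$, and $[V_1][V_3]=[V_2][V_4]$. Since $R$
is factorial, we can write
\[
[V_j]=u_ju_{j+1}\qquad(j\in\Z/4),
\]
with $u_2$ a greatest common divisor of $[V_1]$ and $[V_2]$. Put $m_j=\lw(u_j)$
and $L_j=L(m_j)$. By Proposition~\ref{mink},
\begin{equation}\label{add}
V_j\cong L(m_j+m_{j+1}),\qquad N(m_j+m_{j+1})=N(m_j)+N(m_{j+1}).
\end{equation}
The $m_j$ add up to the highest $l$-weight of $S$, so they satisfy $(*)$. It
remains to show that the four products $L_j\otimes L_{j+1}$ are simple.

Suppose not. Among the nonzero depths of composition factors of these four
products, choose a minimal one $\a$. Let $n_j$ be the number of factors of depth
$\a$ of $L_j\otimes L_{j+1}$, and let $n$ be the number for
$L_1\otimes L_2\otimes L_3\otimes L_4$. In $R$ we have
\[
[L_j][L_{j+1}]=[V_j]+n_j\,[L(m_j+m_{j+1}-\a)]+\cdots,
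\]
where the omitted terms have depths $\b\not\le\a$. Multiply this by the same
identity for $j+2$. As $V_j\otimes V_{j+2}$ is simple, we obtain
\begin{equation}\label{count}
n=n_j+n_{j+2}\qquad(j\in\Z/4).
\end{equation}

Next, assume that $n_j\ne0$. By \eqref{sub} and \eqref{add},
\[
N(m_j+m_{j+1}-\a)\subset N(m_j+m_{j+1}).
\]
By Corollary~\ref{compat}~(a), $m_j+m_{j+1}$ is compatible with $m_{j+2}+m_{j+3}$.
By \eqref{add} and part (b), it is compatible with $m_{j+2}$ and with $m_{j+3}$
separately. Part (c) now gives
\[
\langle\a,m_{j+2}\rangle=\langle\a,m_{j+3}\rangle=0 .
\]

Hence, for every $j$, Proposition~\ref{ineq} applies to the sequence
$(m_{j-1},m_j,m_{j+1},m_{j+2})$. Together with \eqref{count}, it yields
\[
n\ge n_{j-1}+n_j+n_{j+1}=n+n_j .
\]
So all the $n_j$ vanish, which contradicts the choice of $\a$.
\end{proof}

\subsection{}
We deduce Theorem~\ref{main}. Grouping the roots of the Drinfeld polynomials
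writes any simple object of $\CC$, in a unique way, as a tensor product of twists
of simple objects of $\CC_\Z$ by parameters which are distinct modulo $q^{2\Z}$
\cite[\S3.7]{HL1}. Each prime belongs to a single one of these twisted
subcategories. We may therefore assume that $S\in\CC_\Z$.

We argue by induction on $\dim S$, the case of the trivial module being clear.
Apply Theorem~\ref{refine} with
\[
V_1=P_1,\quad V_3=P_2\otimes\cdots\otimes P_a,\quad
V_2=P'_1,\quad V_4=P'_2\otimes\cdots\otimes P'_b .
\]
Since $P_1\cong L_1\otimes L_2$ is prime, either $L_1$ or $L_2$ is trivial. If
$L_1$ is trivial, then $P'_1\cong P_1\otimes L_3$, and so $P'_1\cong P_1$. If $L_2$
is trivial, then $V_4\cong L_4\otimes P_1$. The induction hypothesis for $V_4$ then
shows that $P_1\cong P'_j$ for some $j\ge2$.

In both cases we can cancel $[P_1]$ in the commutative domain $R$. A simple object
is determined by its class, so the induction hypothesis for $V_3$ finishes the
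proof. \qed

\section{Applications}\label{sec7}

\subsection{}
Let $\mathfrak n$ be a maximal nilpotent subalgebra of $\g$, and let
$\mathbf B^*$ be the dual canonical basis of $U_v(\mathfrak n)$. Call an element
$b\ne1$ of $\mathbf B^*$ \emph{prime} if it is not, up to a power of $v$, a product
of two elements of $\mathbf B^*\setminus\{1\}$.

\begin{corollary}\label{dcb}
In types $A,D,E$, every element of $\mathbf B^*$ is a product of prime elements,
up to a power of $v$, and the factors are unique up to order.
\end{corollary}

\begin{proof}
The structure constants of $\mathbf B^*$ lie in $\N[v^{\pm1}]$. Hence a product of
basis elements belongs to $v^\Z\mathbf B^*$ if and only if it is a basis element
at $v=1$. By \cite{HL2}, this specialization is the Grothendieck ring of $\CC_Q$,
with its basis of simple objects. For $Q$ bipartite, these objects are covered by
Theorem~\ref{main}. Their tensor factors lie again in $\CC_Q$, because highest
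$l$-weights add.
\end{proof}

\subsection{}
Let $F$ be a non-archimedean local field, and let $\times$ denote normalized
parabolic induction for smooth complex representations of the groups $GL_n(F)$.
Call an irreducible representation of $GL_n(F)$, $n\ge1$, \emph{prime} if it is
not induced from a proper parabolic subgroup.

\begin{corollary}\label{padic}
Every irreducible representation of $GL_n(F)$ is isomorphic to
$\pi_1\times\cdots\times\pi_k$ with all $\pi_j$ prime. The $\pi_j$ are unique up
to isomorphism and order.
\end{corollary}

\begin{proof}
Every irreducible representation is, in a unique way, a product of irreducible
representations supported on distinct cuspidal lines, and all such products are
irreducible \cite{Z}. So we may work on one line. The Grothendieck ring of the
representations supported on an interval of $N$ points of this line, with its
basis of irreducibles, is the specialization at $v=1$ of $U_v(\mathfrak n)$ in
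type $A_N$, with its dual canonical basis (see \cite{A,LNT,LM}). Now apply
Corollary~\ref{dcb}.
\end{proof}

\subsection{}
We end with two questions. First, condition $(*)$ served only to make
Theorem~\ref{graded} available. A graded lift of $\CC_\ell$ satisfying (G0)--(G3)
for every $\ell$ would therefore extend Theorem~\ref{main} to all simple objects
in type $E_n$. We expect graded quiver varieties to provide one, but we have not
proved this.

Secondly, Theorem~\ref{reciprocity} determines the orders of the poles of
$R$-matrices only asymptotically. We do not know whether $d(m,n)=f(m,n)$ holds
for all pairs of simple modules.

\begin{thebibliography}{CMMM}
\small

\bibitem[A]{A} S. Ariki, On the decomposition numbers of the Hecke algebra of
$G(m,1,n)$, J. Math. Kyoto Univ. 36 (1996).

\bibitem[BMRS]{BMRS} A. Benito, G. Muller, J. Rajchgot, K. E. Smith, Singularities
of locally acyclic cluster algebras, Algebra Number Theory 9 (2015).

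\bibitem[C]{C} P. Cao, $F$-invariant in cluster algebras, arXiv:2306.11438.

\bibitem[CP1]{CP1} V. Chari, A. Pressley, Quantum affine algebras, Comm. Math.
Phys. 142 (1991).

\bibitem[CP2]{CP2} V. Chari, A. Pressley, Factorization of representations of
quantum affine algebras, in Modular Interfaces, AMS/IP Stud. Adv. Math. 4 (1997).

\bibitem[CMMM]{CMMM} M.-W. Cheung, T. Magee, T. Mandel, G. Muller, Valuative
independence and cluster theta reciprocity, arXiv:2505.09585.

\bibitem[D]{D} I. Damiani, La $\mathcal R$-matrice pour les alg\`ebres quantiques
de type affine non tordu, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[F1]{F1} J. Fei, Combinatorics of $F$-polynomials, Int. Math. Res. Not.
(2023).

\bibitem[F2]{F2} J. Fei, Tropical $F$-polynomials and general presentations,
J. London Math. Soc. 107 (2023).

\bibitem[FH]{FH} E. Frenkel, D. Hernandez, Baxter's relations and spectra of
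quantum integrable models, Duke Math. J. 164 (2015).

\bibitem[FM]{FM} E. Frenkel, E. Mukhin, Combinatorics of $q$-characters of
finite-dimensional representations of quantum affine algebras, Comm. Math. Phys.
216 (2001).

\bibitem[FR]{FR} E. Frenkel, N. Reshetikhin, The $q$-characters of representations
of quantum affine algebras and deformations of $\mathcal W$-algebras, Contemp.
Math. 248 (1999).

\bibitem[Fu]{Fu} R. Fujita, Geometric realization of Dynkin quiver type quantum
affine Schur--Weyl duality, Int. Math. Res. Not. (2020).

\bibitem[FQ]{FQ} R. Fujita, F. Qin, Freezing operators in representation theory of
quantum loop algebras, arXiv:2601.00687.

\bibitem[H]{H} D. Hernandez, Simple tensor products, Invent. Math. 181 (2010).

\bibitem[HL1]{HL1} D. Hernandez, B. Leclerc, Cluster algebras and quantum affine
algebras, Duke Math. J. 154 (2010).

\bibitem[HL2]{HL2} D. Hernandez, B. Leclerc, Quantum Grothendieck rings and derived
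Hall algebras, J. Reine Angew. Math. 701 (2015).

\bibitem[HZ]{HZ} D. Hernandez, H. Zhang, Shifted Yangians and polynomial
$R$-matrices, Publ. Res. Inst. Math. Sci. 60 (2024).

\bibitem[KKK]{KKK} S.-J. Kang, M. Kashiwara, M. Kim, Symmetric quiver Hecke
algebras and $R$-matrices of quantum affine algebras, II, Duke Math. J. 164 (2015).

\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, Monoidal
categorification of cluster algebras, J. Amer. Math. Soc. 31 (2018).

\bibitem[KKOP]{KKOP} M. Kashiwara, M. Kim, S.-j. Oh, E. Park, Monoidal
categorification and quantum affine algebras II, Invent. Math. 236 (2024).

\bibitem[LM]{LM} E. Lapid, A. M\'{\i}nguez, Geometric conditions for
$\square$-irreducibility of certain representations of the general linear group
over a non-archimedean local field, Adv. Math. 339 (2018).

\bibitem[L]{L} B. Leclerc, Imaginary vectors in the dual canonical basis of
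$U_q(\mathfrak n)$, Transform. Groups 8 (2003).

\bibitem[LNT]{LNT} B. Leclerc, M. Nazarov, J.-Y. Thibon, Induced representations of
affine Hecke algebras and canonical bases of quantum groups, Progr. Math. 210
(2003).

\bibitem[N1]{N1} H. Nakajima, Quiver varieties and finite dimensional
representations of quantum affine algebras, J. Amer. Math. Soc. 14 (2001).

\bibitem[N2]{N2} H. Nakajima, Quiver varieties and cluster algebras, Kyoto J. Math.
51 (2011).

\bibitem[Q]{Q} F. Qin, Triangular bases in quantum cluster algebras and monoidal
categorification conjectures, Duke Math. J. 166 (2017).

\bibitem[R]{R} C. S. Rajan, Unique decomposition of tensor products of irreducible
representations of simple algebraic groups, Ann. of Math. 160 (2004).

\bibitem[S]{S} H. Sakamoto, Monoidal analog of cluster-tilting theory and monoidal
reachability of acyclic cluster algebras, arXiv:2611.34918.

\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, Canonical bases and KLR-algebras,
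J. Reine Angew. Math. 659 (2011).

\bibitem[Y]{Y} C. Young, Quantum loop algebras and $\ell$-root operators,
Transform. Groups 20 (2015).

\bibitem[Z]{Z} A. Zelevinsky, Induced representations of reductive
$\mathfrak p$-adic groups II, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}

\end{document}
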